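\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem*{main}{Main Theorem}
\newtheorem*{claim}{Claim}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Df}{\mathrm{DIFF}}
\newcommand{\met}{\mathrm{MET}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cx}{cx}

\begin{document}

\title{Sphere Bundles with No Nonnegatively Curved Fiberwise Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every odd $n\geq11$, we construct topologically trivial smooth
$\bS^n$-bundles that carry no fiberwise metric of nonnegative sectional
curvature. For large $n$, they can be chosen to carry fiberwise metrics of
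positive scalar curvature. The obstruction is that, in the presence of a framed
section, a lower curvature bound and an upper diameter bound on the fibers make
the higher Franz--Reidemeister torsion classes nilpotent of bounded order.
It follows that on a closed oriented manifold of odd dimension at least $11$,
no path component of the space of positively, or nonnegatively, curved metrics
is contractible.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction and statement of results}

Let $M$ be a closed smooth manifold. A \emph{smooth $M$-bundle} is a fiber
bundle with fiber $M$ and structure group $\Df(M)$. A \emph{fiberwise metric}
on it is a continuously varying choice of a Riemannian metric on each fiber.

Farrell, Gang, Knopf, and Ontaneda \cite{FGKO} used Ricci flow to show that a
sphere bundle with a $1/4$-pinched fiberwise metric is linear. With the
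calculations of Farrell and Hsiang \cite{FH}, this gives sphere bundles that
have no such metric. We show that nonexistence persists when there is no upper
curvature bound, and even when the lower bound is negative.

\begin{main}
Let $n\geq11$ be odd. There is a topologically trivial smooth $\bS^n$-bundle
over a product of $4$-spheres that admits no fiberwise metric of nonnegative
sectional curvature.

More generally, for each $D>0$ there is an integer $N=N(n,D)$ with the
following property. Every closed connected oriented $n$-manifold $M$ is the
fiber of a topologically trivial smooth bundle over $(\bS^4)^N$ that admits no
fiberwise metric with $\sec\cdot\diam^2\geq-D^2$.
\end{main}

The obstruction is Theorem~\ref{Cover} below, which holds in every fiber
dimension. It is an analogue for bundles of Gromov's Betti number theorem
\cite{Gr}, and the quantity it bounds is the order of nilpotence of the higher
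torsion classes. It also has the following consequences.

\begin{corollary}\label{Spaces}
Let $M$, $D$, and $N$ be as above. Let $\mathcal R$ be a path component of the
space of metrics on $M$ defined by one of the conditions $\sec>0$, $\sec\geq0$,
or $\sec\cdot\diam^2\geq-D^2$. Then $H_{4i-1}(\mathcal R;\Q)\neq0$ for some
$1\leq i\leq N$.
\end{corollary}

\begin{corollary}\label{Scalar}
For all sufficiently large odd $n$, the sphere bundle in the Main Theorem can
be chosen to admit a fiberwise metric of positive scalar curvature. Hence the
inclusion $\met^{\sec>0}(\bS^n)\subset\met^{\mathrm{scal}>0}(\bS^n)$ of spaces
of metrics is not a weak homotopy equivalence.
\end{corollary}

\begin{remark}
To our knowledge, the only earlier obstructions to fiberwise positive curvature
on high-dimensional sphere bundles that do not assume pinching come from the
Dirac operator \cite{Hi,CSS}. These already obstruct positive scalar curvature.
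Our bundles are fiberwise connected sums of Hatcher's bundles, which represent
the Farrell--Hsiang classes. In high dimensions a single Hatcher bundle admits
positive scalar curvature \cite{BHSW}, positive Ricci curvature \cite{BWW}, and
some positive intermediate Ricci curvatures \cite{RW}. Nontrivial higher
homotopy in spaces, or moduli spaces, of positively curved metrics was found
for particular classes of manifolds in \cite{Fr,He}. Note also that the
differentiable sphere theorem, on which \cite{FGKO} rests, fails without
pinching \cite{HLY}.
\end{remark}

The proof has two parts. Part~\ref{Topology} constructs bundles whose torsion
has arbitrarily high nonzero powers. Part~\ref{Geometry} shows that a lower
curvature bound forbids this. There we adapt to families several ideas from the
theory of collapsing. The concave functions are those of Perelman \cite{Pe} and
Kapovitch \cite{Ka}. Coverings by their superlevel sets are due to Mitsuishi
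and Yamaguchi \cite{MY}. Fujioka lifted such coverings to collapsing spaces
\cite{Fu1} and obtained an additive formula for the Euler characteristic
\cite{Fu2}. The induction in which rescaling raises the dimension of the limit
is Yamaguchi's \cite{Ya}. Our task is to make these constructions continuous in
the parameter, after dividing the base into a number of open sets that does not
depend on its dimension.

\begin{remark}
The argument gives no explicit value of $N$. It does not treat even-dimensional
spheres, and it does not decide whether a single Hatcher bundle admits positive
sectional curvature. We do not know whether our bundles admit fiberwise
positive Ricci curvature.
\end{remark}

\part{Topology}\label{Topology}

\section{Notations and definitions}

All fibers are compact and oriented, and structure groups preserve
orientation. Bases are smooth manifolds, not necessarily compact or connected.
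Up to equivalence, we may and do assume that total spaces and projections are
smooth. Corners of fibers are rounded.

For a bundle $E\to B$, we write $E_b$ for the fiber over $b$ and $T^vE$ for the
vertical tangent bundle. In a local trivialization, a fiberwise metric is a
continuous map to the space of metrics with the smooth topology. Distances,
balls, geodesics, and Lipschitz constants always refer to the fibers. Sections
need only be continuous. A section $s$ is \emph{framed} if $s^*T^vE$ is
trivial. A section homotopic to a framed section is framed.

A bundle is \emph{unipotent} if, over each component of the base, the rational
homology of the fiber has a monodromy-invariant filtration with trivial action
on the quotients.

\section{Higher torsion and lower curvature bounds}

A unipotent bundle $W\to B$, whose fibers may have boundary, has higher
Franz--Reidemeister torsion classes $\tau_{2i}(W)\in H^{4i}(B;\R)$, $i\geq1$.
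We use the following properties of $\tau=\tau_{2i}$, all from \cite{Ig}.
\begin{itemize}
\item[(T1)] $\tau$ is natural. It vanishes on trivial bundles and on oriented
linear disk bundles.
\item[(T2)] $\tau(W\times[0,1])=\tau(W)$.
\item[(T3)] Let $W=W_1\cup W_2$, where $W_0=W_1\cap W_2$ is a codimension-zero
subbundle of the vertical boundaries of both $W_1$ and $W_2$. If $W_0,W_1,W_2$
are unipotent, then so is $W$, and $\tau(W)=\tau(W_1)+\tau(W_2)-\tau(W_0)$.
\item[(T4)] If the fibers are closed and even-dimensional, then $\tau_{2i}(W)$
is a constant multiple of the transfer of the degree $4i$ Chern character of
$T^vW\otimes\mathbb C$.
\end{itemize}
These are stated in \cite{Ig} for compact bases. They extend to all bases,
because $H^*(B;\R)$ is the inverse limit of the cohomology of the compact
codimension-zero submanifolds of $B$.

\begin{lemma}\label{Hatcher}
For odd $n\geq11$, there is a smooth $\bS^n$-bundle $\Sigma\to\bS^4$ with a
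framed section and with $\tau_2(\Sigma)\neq0$.
\end{lemma}

\begin{proof}
Let $\xi$ be a fiber homotopically trivial $5$-plane bundle over $\bS^4$ with
$p_1(\xi)\neq0$. For $n\geq11$, Hatcher's construction \cite[\S1]{GI} gives a
$\bD^n$-bundle $H\to\bS^4$ for which $\tau_2(H)$ is a nonzero multiple of
$p_1(\xi)$. This bundle contains a trivial $\bD^n$-bundle and embeds fiberwise
in another, so $T^vH$ is trivial. As $n$ is odd, (T4) shows that the vertical
boundary of $H$ has zero torsion. Let $\Sigma$ be the fiberwise double of $H$.
Then $\tau_2(\Sigma)=2\tau_2(H)$ by (T3).
\end{proof}

Call a bundle \emph{elementary} if it is unipotent and all of its classes
$\tau_{2i}$ vanish. The geometric input to the Main Theorem is the following.

\begin{theorem}\label{Cover}
For $n\geq2$ and $D>0$, there is an integer $N=N(n,D)$ with the following
property. Let $E\to B$ be a smooth bundle with closed connected
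$n$-dimensional fibers. Suppose that $E$ has a framed section and a fiberwise
metric with $\sec\cdot\diam^2\geq-D^2$. Then $B$ is covered by $N$ open sets
over each of which $E$ is elementary.

In particular, if $E$ is unipotent, then every product of $N$ of its higher
torsion classes is zero.
\end{theorem}

The last assertion follows from the first by the usual relative cup product
argument. The framed section cannot be omitted, as the round sphere bundles of
vector bundles over complex projective spaces show. Theorem~\ref{Cover} is
proved in Part~\ref{Geometry}.

\section{Proof of the Main Theorem}

\begin{proof}[Proof of Main Theorem]
Let $N=N(n,D)$ be given by Theorem~\ref{Cover}, and put $B=(\bS^4)^N$. Remove a
trivial open disk bundle around the framed section of $\Sigma$. What remains is
a $\bD^n$-bundle $\Sigma'$ with trivialized boundary. Choose $N$ disjoint disks
in $M$. In $B\times M$, replace the $i$th disk by the pullback of $\Sigma'$
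under the $i$th projection $B\to\bS^4$, and call the result $E$.

The bundle $E$ is topologically trivial by the Alexander trick. It is unipotent
because $B$ is simply connected, and a point outside the disks gives a framed
section. Let $x_1,\dots,x_N$ be the standard generators of $H^4(B;\R)$. By (T1)
and (T3), $\tau_2(E)=t(x_1+\dots+x_N)$ with $t\neq0$. Hence
\[
\tau_2(E)^N=N!\,t^N x_1\cdots x_N\neq0 .
\]
By Theorem~\ref{Cover}, $E$ has no fiberwise metric with
$\sec\cdot\diam^2\geq-D^2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Spaces}]
The structure group of $E$ reduces to the identity component of $\Df(M)$, which
preserves $\mathcal R$. Let $Q\to B$ be the associated bundle with fiber
$\mathcal R$. For any map from a closed manifold $B'$ to $Q$, the pullback of
$E$ to $B'$ has a tautological fiberwise metric, so Theorem~\ref{Cover} applies
to it. Closed oriented manifolds generate rational homology. Therefore
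$\tau_2(E)^N$ pulls back to zero in $H^{4N}(Q;\R)$.

In the Serre spectral sequence of $Q\to B$, some differential
$E_r^{4N-r,r-1}\to E_r^{4N,0}$ is thus nonzero. The cohomology of $B$ lies in
degrees divisible by $4$. So $r=4i$ with $1\leq i\leq N$, and
$H^{4i-1}(\mathcal R;\R)\neq0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Scalar}]
Let $\Df_*(\bS^n)$ be the group of diffeomorphisms that fix a point and a frame
there. By \cite[Theorem~1.9]{BHSW}, for large $n$ the group
$\pi_4B\Df_*(\bS^n)\otimes\Q$ is spanned by bundles with fiberwise positive
scalar curvature. Since $\tau_2$ is a nonzero homomorphism on this group, we
may choose $\Sigma$ to be such a bundle. The Gromov--Lawson connected sum
construction works in compact families \cite[\S2]{BHSW}. So for $M=\bS^n$, the
bundle $E$ has fiberwise positive scalar curvature. If the inclusion were a
weak equivalence, obstruction theory would deform this fiberwise metric to one
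with $\sec>0$.
\end{proof}

\part{Geometry}\label{Geometry}

\section{Outline of the argument}

We prove Theorem~\ref{Cover} by contradiction. We cut a sequence of
counterexamples into boundedly many pieces, keep a piece that is still a
counterexample, and magnify it until its limit has larger dimension. This
section sets up the cutting and the limits.

For a bundle $W$, let $\cx(W)\leq\infty$ be the least number of open sets that
cover the base and over each of which $W$ is elementary. For open sets $U,U'$,
\begin{equation}\label{subadd}
\cx(W|_{U\cup U'})\leq\cx(W|_U)+\cx(W|_{U'}).
\end{equation}

\subsection{Cutting a bundle into pieces}
Let $E\to U$ have closed fibers, and let $V$ be a smooth vertical vector field
with flow $\phi_t$. A closed set $A\subset E$ is \emph{trapped} by $V$ if
$\phi_t(A)\subset\operatorname{int}A$ for all $t>0$. Finite unions and
intersections of trapped sets are trapped. In the spirit of Conley \cite{Co},
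we call a smooth $a:E\to[0,1]$ a \emph{Lyapunov function} for $A$ if
\[
\{a=1\}\subset A\subset\{a>0\}
\qquad\text{and}\qquad Va>0\ \text{ on }\{0<a<1\}.
\]
Then $Va\geq0$ everywhere.

\begin{lemma}\label{Union}
\textup{(a)} Each set $A$ trapped by $V$ has a Lyapunov function $a$. The set
$[A]=\{a\geq1/2\}$ is a subbundle whose equivalence class depends only on $A$
and $V$.

\textup{(b)} If $A_1,\dots,A_m$ are trapped by $V$, and
$A_I=\bigcap_{i\in I}A_i$, then
\[
\cx[A_1\cup\dots\cup A_m]\leq\prod_{I\neq\emptyset}\cx[A_I].
\]
\end{lemma}

We prove this in Section~\ref{sec:union}.

Now give $E$ a fiberwise metric. A function is \emph{$\lambda$-concave} if its
second derivative along unit-speed geodesics is at most $\lambda$, in the sense
of distributions. A continuous function $f$ is \emph{semiconcave} near a point
of $E$ if it is $\lambda$-concave, for some $\lambda$, on a neighborhood of that
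point in $E$. There the one-sided derivative $df(v)$ is concave and positively
homogeneous on each vertical tangent space, and lower semicontinuous on $T^vE$.

Call a continuous $f:E\to\R$ \emph{regular} if it is semiconcave near each of
its zeros, and each zero has a vertical vector $v$ with $df(v)>0$. A partition
of unity then gives a field $V$ with $df(V)>0$ near $f^{-1}(0)$. This field
traps $\{f\geq0\}$, and we write $[f]$ for the resulting bundle.

A bundle over $U\times[0,1]$ has equivalent ends. So $[f]$ does not depend on
$V$, the set of choices being convex. For the same reason, $[f]$ is unchanged by
a \emph{regular homotopy}, that is, a homotopy that is regular as a function on
$E\times[0,1]$.

\subsection{Passing to a limit}
Let $\cA_k$ be the space of pointed complete Alexandrov spaces of curvature
$\geq-1$ and dimension $\leq k$. It is compact in the pointed Gromov--Hausdorff
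topology. Fix a metric on $\cA_n$ that induces this topology. We use the
following standard facts \cite{BGP,Pt}.
\begin{itemize}
\item[(C1)] If the curvature is $\geq-\delta^2$, a distance function $d(a,\cdot)$
is $(\delta+1/\rho)$-concave where $d(a,\cdot)\geq\rho$.
\item[(C2)] Suppose the curvature is $\geq-1$, and $a,a'\in\bar B(p,1)$. The
points at a fraction $t\in(0,1]$ of the way along minimal geodesics from $p$ to
$a$ and $a'$ are at least $t\,d(a,a')/2$ apart.
\item[(C3)] For $\rho,\ve\leq1$, a closed ball of radius $\rho$ in a space in
$\cA_k$ has at most $C_k\ve^{-k}$ points that are $\ve\rho/40$-separated. Each
ball in a $k$-dimensional Alexandrov space has, for some $c>0$ and all small
$\ve$, at least $c\ve^{-k}$ points that are $\ve$-separated.
\end{itemize}

A \emph{pointed family} is a bundle $E\to U$ with closed connected
$n$-dimensional fibers, a fiberwise metric with $\sec\geq-1$, and a framed
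section $s$. A sequence of pointed families $E_j\to U_j$ \emph{converges} to
$(X,o)\in\cA_n$ if two conditions hold.
\begin{itemize}
\item There are pointed Gromov--Hausdorff approximations
$\Psi_b:(E_{j,b},s_j(b))\to(X,o)$ whose errors tend to zero uniformly in
$b\in U_j$.
\item Each $x\in X$ has \emph{lifts}: framed sections $x_j$ such that
$\Psi_b(x_j(b))\to x$ uniformly in $b$.
\end{itemize}
The maps $\Psi_b$ need not be continuous in $b$. To \emph{refine} a sequence is
to pass to a subsequence and replace each $U_j$ by an open subset.

\begin{lemma}\label{Converge}
Let $W_j\to U_j$ be bundles with $\cx(W_j)\to\infty$. Each of the following can
be arranged by a refinement that preserves $\cx(W_j)\to\infty$.

\textup{(a)} A given sequence of continuous maps from $U_j$ to a compact metric
space converges uniformly to a constant.

\textup{(b)} A given sequence of pointed families over $U_j$ converges.
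\end{lemma}

We prove this in Section~\ref{sec:converge}. That is where the framing is used.

\section{Blowing up a sequence of counterexamples}

A \emph{bad sequence} consists of pointed families $E_j\to U_j$ that converge to
a space $(X,o)$ of dimension $k\geq1$, together with continuous $1$-Lipschitz
functions $h_j:E_j\to[-1,\infty)$. We require constants $R$ and $\ve_j\to0$ for
which the following hold.
\begin{itemize}
\item[(B1)] $1\leq h_j(s_j)\leq R$, and $h_j=-1$ outside $B(s_j,R)$.
\item[(B2)] The function $h_j$ is semiconcave on $\{h_j>-1\}$. If $y\neq z$ lie
in this set and in one fiber, and $v$ is the initial unit vector of a minimal
geodesic from $z$ to $y$, then
\[
dh_j(v)\geq\frac{h_j(y)-h_j(z)}{d(y,z)}-\ve_j .
\]
\item[(B3)] $\cx[h_j]\to\infty$.
\end{itemize}
Taking $y=s_j$ in (B2) shows that for large $j$, the functions $h_j-t$,
$0\leq t\leq1/2$, form a regular homotopy. In particular, (B3) makes sense.
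All assertions below are meant for large $j$.

Fix a bad sequence. We first measure the scale at which the fibers stop looking
$k$-dimensional. For $y\in E_{j,b}$ and $0<\ell\leq1$, let $\Theta(y,\ell)$ be
the distance in $\cA_n$ from $(\ell^{-1}E_{j,b},y)$ to $\cA_k$. Fix a continuous
nondecreasing $\chi$ that equals $0$ on $[0,1]$ and $1$ on $[2,\infty)$. For
$\eta>0$, define a continuous function on $E_j$ by
\[
r_\eta(y)=\sup_{0<\ell\leq1}\ell\,\chi\big(\Theta(y,\ell)/\eta\big).
\]
If $k=n$, then $r_\eta=0$. If $k<n$ and $\eta$ is small, then $r_\eta>0$,
because $\R^n\notin\cA_k$.

\begin{lemma}\label{Radius}
If $y_j\in E_{j,b_j}$ and $0<\delta_j\leq r_\eta(y_j)$, then every limit of
$(\delta_j^{-1}E_{j,b_j},y_j)$ has dimension greater than $k$. Consequently
$r_\eta\to0$ uniformly on $B(s_j,R+1)$.
\end{lemma}

\begin{proof}
There are $\ell_j\in[\delta_j,1]$ with $\Theta(y_j,\ell_j)>\eta$. A subsequence
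of $(\ell_j^{-1}E_{j,b_j},y_j)$ converges to a space of dimension at least
$k+1$. For small $\ve$, its unit ball has $c\ve^{-k-1}$ points that are
$4\ve$-separated. Approximate them in $E_{j,b_j}$, and apply (C2) at $y_j$ with
$t=\delta_j/\ell_j$. This gives equally many $\ve$-separated points in the unit
ball of the limit at scale $\delta_j$, so (C3) gives the first assertion. For
the second, note that a constant sequence $\delta_j$ would give a rescaling of
$X$ as the limit.
\end{proof}

Let $f:E_j\to\R$ be continuous and $\lambda$-Lipschitz. We call $f$
\emph{$(\lambda,\eta)$-peaked} on a set $O$ if it is semiconcave near $O$ and
has the following property. For every unit-speed minimal geodesic
$\gamma:[0,\ell]\to E_{j,b}$ from $z\in O$ to $y\in O$, with $\ell>0$,
\begin{equation}\label{weak}
df(\gamma'(0))\geq\frac{f(y)-f(z)}{\ell}-\lambda\ell ,
\end{equation}
and if $\ell>r_\eta(y)$, then also
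\begin{equation}\label{strong}
df(\gamma'(0))\geq\frac{f(y)-f(z)}{\ell},\qquad
f(\gamma(\ell/2))\geq\frac{f(y)+f(z)}2+\ell^2 .
\end{equation}
The property survives increasing $\lambda$ and decreasing $\eta$. A finite
minimum of functions that are peaked on $O$ is peaked on $O$.

\begin{lemma}\label{Concave}
Let $x\in X$ have lifts $x_j$. There are $\lambda,\eta>0$ and functions
$f_j:E_j\to[-1,\infty)$ such that $f_j(x_j)=1$, $f_j=-1$ outside $B(x_j,1/8)$,
and $f_j$ is $(\lambda,\eta)$-peaked on $\{f_j>-1\}$.
\end{lemma}

This is proved in Section~\ref{sec:concave}. The next two lemmas, proved in
Sections~\ref{sec:local} and~\ref{sec:rescale}, carry out the cutting and the
magnification.

\begin{lemma}\label{Local}
After refining the bad sequence, there are constants $\lambda,\eta,\mu>0$,
regular functions $F_j$, and framed sections $\sigma_j$ with the following
properties. The set $\{F_j\geq0\}$ lies in $B(s_j,R+1)$, the function $F_j$ is
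$(\lambda,\eta)$-peaked on it, $F_j(\sigma_j)\geq\mu$, and $\cx[F_j]\to\infty$.
\end{lemma}

\begin{lemma}\label{Rescale}
If a bad sequence has a limit of dimension $k$, then $k<n$, and there is a bad
sequence whose limit has dimension greater than $k$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{Cover}]
If the theorem fails, there are bundles $E_j$ that satisfy its hypotheses and
have $\cx(E_j)\to\infty$. Rescale every fiber to have diameter $D$. Then
$\sec\geq-1$, and by Lemma~\ref{Converge} we may assume that the $E_j$
converge. The limit has diameter $D$, so its dimension is at least $1$. With
$h_j=1$ and $R=D+1$, we obtain a bad sequence. A bad sequence whose limit has
the largest possible dimension now contradicts Lemma~\ref{Rescale}.
\end{proof}

\section{The torsion of a union}\label{sec:union}

\begin{proof}[Proof of Lemma~\ref{Union}]
(a) Choose a smooth $\psi:E\to[0,1]$ with $\psi^{-1}(1)=\phi_1(A)$ and
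$\psi^{-1}(0)=E\setminus\operatorname{int}A$. Put
$a=\int_0^1\psi\circ\phi_t\,dt$. Then $\{a=1\}\subset A\subset\{a>0\}$ and
$Va=\psi\circ\phi_1-\psi$. If $0<a(z)<1$, then $\psi(z)<1$ and
$\psi(\phi_1z)>0$. Also, either $\psi(z)=0$ or $\psi(\phi_1z)=1$. Hence
$Va(z)>0$.

Two Lyapunov functions for $A$ cannot take the values $0$ and $1$ at the same
point. So $1/2$ is a fiberwise regular value of each of their convex
combinations, and Ehresmann's theorem gives (a).

(b) Take a common refinement of the covers of the base that define the numbers
$\cx[A_I]$, and use induction on $m$. It then suffices to show that if $[A]$,
$[A']$, and $[A\cap A']$ are elementary, so is $[A\cup A']$. The boundaries need
not be transverse in each fiber, so we add a variable before applying (T3).

Let $a,a'$ be Lyapunov functions for $A,A'$. Then $aa'$ and $a+a'-aa'$ are
Lyapunov functions for $A\cap A'$ and $A\cup A'$. For $\alpha,\beta>1/2$, put
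\[
G_{\alpha,\beta}=\alpha a+\beta a'-1 .
\]
We have $VG_{\alpha,\beta}>0$ off the set $K$ where both $a$ and $a'$ lie in
$\{0,1\}$. The lines $\alpha=1$ and $\beta=1$ divide the parameters into four
chambers:
\[
\alpha>1>\beta,\qquad \beta>1>\alpha,\qquad \alpha,\beta<1,\qquad \alpha,\beta>1 .
\]
In these chambers, let $c$ be $a$, $a'$, $aa'$, and $a+a'-aa'$, respectively.
On $K$, the functions $G_{\alpha,\beta}$ and $c-1/2$ have the same nonzero sign.
So $0$ is a fiberwise regular value of each of their convex combinations.
Thus $\{G_{\alpha,\beta}\geq0\}$ is equivalent to $[A]$, $[A']$, $[A\cap A']$,
and $[A\cup A']$, respectively.

Consider smooth paths $(\alpha(t),\beta(t))$ in $(1/2,\infty)^2$, from
$(\frac65,\frac45)$ to $(\frac45,\frac65)$, that meet each of the two lines
once and transversally. They may pass through $(1,1)$, so any two are homotopic
through such paths. Put
\[
Z=\{(z,t)\in E\times[0,1]:G_{\alpha(t),\beta(t)}(z)\geq0\}.
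\]
At a zero of the defining function with $z\notin K$, its $V$-derivative is
positive. At a zero with $z\in K$, the path is crossing one of the lines, and
the $t$-derivative is nonzero. So $Z$ is a bundle, and its equivalence class
does not depend on the path.

Suppose that part of the path runs along a ray from the origin and has its
endpoints inside chambers. Write it as $(\alpha_0,\beta_0)/\theta$ with
$\theta_0\leq\theta\leq\theta_1$. The corresponding part of $Z$ is
\[
\big\{(z,\theta):\theta_0\leq\theta\leq
\min\{\alpha_0a(z)+\beta_0a'(z),\,\theta_1\}\big\}.
\]
This is the region under a graph over its end $\theta=\theta_0$. After rounding
corners, it is the product of that end with an interval.

First use the polygonal path with intermediate vertices
$(\frac9{10},\frac35)$ and $(\frac35,\frac9{10})$, smoothed at these vertices.
Its first and last segments lie on rays. It divides $Z$ into $[A]\times[0,1]$,
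$[A\cap A']\times[0,1]$, and $[A']\times[0,1]$, glued along two copies of
$[A\cap A']$. By (T2) and (T3), $Z$ is elementary.

Next use the intermediate vertices $(\frac95,\frac65)$ and $(\frac65,\frac95)$.
This divides $Z$ into three copies of $[A\cup A']\times[0,1]$, glued end to
end. So $[A\cup A']$ is unipotent and has the same torsion as $Z$.
\end{proof}

\section{Convergence of families}\label{sec:converge}

\begin{proof}[Proof of Lemma~\ref{Converge}]
(a) For each $m$, cover the target by $\nu(m)$ open balls of radius $1/m$. Let
$m_j\to\infty$ so slowly that $\cx(W_j)/\nu(m_j)\to\infty$. By \eqref{subadd},
the restriction of $W_j$ to the preimage of one of these balls has
$\cx\geq\cx(W_j)/\nu(m_j)$. Replace $U_j$ by that preimage, and pass to a
subsequence along which the centers converge.

(b) Given $L,\ve>0$, we claim that each pointed family has framed sections that
form an $\ve$-net of $\bar B(s,L)$ in every fiber, and whose number depends only
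on $n$, $L$, and $\ve$. We use a finite-time version of the gradient exponential
map of Perelman and Petrunin \cite[\S3]{Pt}.

Let $\Phi_t$ be the fiberwise gradient flow of $q=d(s,\cdot)^2/2$. We recall two
facts from \cite[\S2.1]{Pt}. The distance between two gradient curves grows at
logarithmic rate at most $\lambda$ if the function is $\lambda$-concave along
the geodesics between them. Gradient curves also depend continuously on the
space, the function, and the initial point. Here $q$ is $(1+\rho)$-concave on
$\bar B(s,\rho)$, and $d(s,\Phi_tz)\leq e^td(s,z)$.

Use the framing to identify $s^*T^vE$ isometrically with $U\times\R^n$. Choose a
continuous $T:U\to(0,\infty)$ so large that $\exp_s$ is $2$-Lipschitz on the
ball of radius $e^{-T}L$. For $|v|\leq L$, put
\[
\Gamma_b(v)=\Phi_{T(b)}\big(\exp_{s(b)}(e^{-T(b)}v)\big).
\]
This is continuous in $(b,v)$, and $\Gamma_b(0)=s(b)$. At time $t$, a minimal
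geodesic between two of these gradient curves lies in $\bar B(s,2e^{t-T}L)$.
Therefore $\Gamma_b$ is $2e^{2L}$-Lipschitz. If $v$ generates a minimal geodesic,
the gradient curve follows it, and $\Gamma_b(v)=\exp v$. So $\Gamma_b$ maps onto
$\bar B(s(b),L)$. Each section $b\mapsto\Gamma_b(v)$ is homotopic to $s$, hence
framed. Letting $v$ run through a fine net proves the claim.

Apply the claim with $(L,\ve)=(m,1/m)$ for $m=1,2,\dots$, and list the resulting
sections of $E_j$ in this order as $s_{j,0}=s_j,s_{j,1},\dots$. Their mutual
distances define a continuous map from $U_j$ to a fixed countable product of
compact intervals. By (a), we may assume that these maps converge uniformly to
a constant, which is a pseudometric on the indices. Let $X$ be the associated
complete metric space, with dense set $\{x^i\}$ and base point $o=x^0$.

Let $i_j\to\infty$ slowly. Define $\Psi_b(z)=x^i$, where $s_{j,i}(b)$ is the
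first point nearest to $z$ among those with $i\leq i_j$. These are the required
approximations, and so $(X,o)\in\cA_n$. To lift $x\in X$, choose $i(j)\leq i_j$
with $x^{i(j)}\to x$, and put $x_j=s_{j,i(j)}$.
\end{proof}

\section{Concavity above the collapsing scale}\label{sec:concave}

\begin{proof}[Proof of Lemma~\ref{Concave}]
The space of directions at $x$ is compact. Choose finitely many minimal
geodesics from $x$ whose directions form a $\pi/8$-net in it, and choose an
interior point $q_\alpha\in B(x,1/4)$ on each. As $a\to q_\alpha$, the directions
of minimal geodesics from $x$ to $a$ converge to the direction of $q_\alpha$.
So there are small balls $B_\alpha$ about $q_\alpha$ on which these directions
differ from that of $q_\alpha$ by at most $\pi/8$. We may assume that
$B_\alpha\subset B(x,1/2)\setminus B(x,2r_0)$ for some $r_0>0$. Put
$\lambda_0=1+1/r_0$. By first variation and (C1), each $z$ near $x$ has an index
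$\alpha$ with
\begin{equation}\label{drop}
d(a,z)-d(a,x)\leq-d(x,z)/2\qquad\text{for all }a\in B_\alpha .
\end{equation}

By (C3), there is $c>0$ such that for small $\ve$, each $B_\alpha$ contains a
finite $2\ve$-separated set $S_\alpha$ with at least $c\ve^{-k}$ points. Fix
such an $\ve<\min\{1,c/(2C_k)\}$, and put
\[
\kappa=\ve^2/16,\qquad K=(2\lambda_0+8)/\kappa^2,\qquad
\varphi(t)=t-Kt^2/2 .
\]
Choose $\rho>0$ with $4\rho\leq\min\{1/K,r_0,1/4\}$ and so that \eqref{drop}
holds on $B(x,4\rho)$. Lift each $a\in S_\alpha$ to sections $a_j$. On
$B(x_j,3\rho)$, define
\[
\psi_a=d(a_j,\cdot)-d(a_j,x_j),\qquad
g_\alpha=\frac1{|S_\alpha|}\sum_{a\in S_\alpha}\varphi(\psi_a),\qquad
g=\min_\alpha g_\alpha .
\]
On this ball, $r_0\leq d(a_j,\cdot)\leq1$ and $0\leq\varphi'(\psi_a)\leq2$. Since
$\varphi(t)\leq t$, inequality \eqref{drop} gives $g\leq-\rho/4$ where
$d(x_j,\cdot)\geq\rho$. We may therefore define a continuous function by
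\[
f_j=\max\{1+9g/\rho,\,-1\}\ \text{ on }B(x_j,3\rho),\qquad f_j=-1\ \text{ elsewhere}.
\]
It is uniformly Lipschitz, $f_j(x_j)=1$, and $\{f_j>-1\}\subset B(x_j,\rho)$.
It remains to prove \eqref{weak} and \eqref{strong} for each $g_\alpha$.

Let $\gamma:[0,\ell]\to E_{j,b}$ be a minimal geodesic from $z$ to $y$, both in
$B(x_j,\rho)$. Let $e(t)\in[0,1]$ be the average of $(\psi_a\circ\gamma)'(t)^2$
over $a\in S_\alpha$. By (C1),
\[
(g_\alpha\circ\gamma)''\leq2\lambda_0-Ke .
\]
This gives semiconcavity and \eqref{weak}. Suppose that
$\int_0^\ell e\geq\kappa\ell$. As $0\leq e\leq1$,
\[
\int_0^\ell(\ell-t)\,e\,dt\geq\frac{\kappa^2\ell^2}2,\qquad
\int_0^\ell\frac{\min\{t,\ell-t\}}2\,e\,dt\geq\frac{\kappa^2\ell^2}8 .
\]
Integrating the differential inequality against these two kernels gives
\eqref{strong}.

Now suppose that $\int_0^\ell e<\kappa\ell$. We will show that
$\Theta(y,\ell)\geq2\eta$ for a fixed $\eta>0$. Then $\ell\leq r_\eta(y)$, and
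there is nothing more to prove.

There is $t_0\in[\ell/4,3\ell/4]$ at which all $\psi_a\circ\gamma$ are
differentiable and $e(t_0)\leq2\kappa$. Put $p=\gamma(t_0)$, $d_0=d(p,y)$, and
$\sigma=\ve\ell/100$. At least half of the points $a\in S_\alpha$ satisfy
$|(\psi_a\circ\gamma)'(t_0)|\leq\ve/2$. For each of them, choose a minimal
geodesic from $p$ to $a_j$. Its initial unit vector $\xi_a$ satisfies
$|\langle\xi_a,\gamma'(t_0)\rangle|\leq\ve/2$. Let $p_a$ be the point at a
fraction $\sigma$ of the way along it.

The points $p_a$ lie in $\bar B(p,\sigma)$, and they are $\ve\sigma/2$-separated
by (C2). On this ball, the distances from $y$ and $z$ are $(6/\ell)$-concave.
So from $p$ to $p_a$, each increases by at most
$\ve\sigma/2+3\sigma^2/\ell\leq\ve\sigma$. Their sum is at least $\ell$, and
therefore
\[
|d(y,p_a)-d_0|\leq\ve\sigma .
\]

Thus the $p_a$ lie in a thin slab, and we can stack copies of it. For integers
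$0\leq i\leq1/\ve$, let $p_{a,i}$ be the point at a fraction
$1-3i\ve\sigma/d_0\geq1/2$ of the way along a minimal geodesic from $y$ to $p_a$.
It lies in $\bar B(p,5\sigma)$, and its distance from $y$ is within $\ve\sigma$
of $d_0-3i\ve\sigma$. Points with different $i$ are therefore at least
$\ve\sigma$ apart. Points with the same $i$ are at least $\ve\sigma/8$ apart,
by (C2). There are at least $c\ve^{-k-1}/2>C_k\ve^{-k}$ points in all.

So $(\ell^{-1}E_{j,b},y)$ has a closed ball of radius $\ve/20$, centered within
distance $1$ of the base point, with more than $C_k\ve^{-k}$ points at mutual
distances at least $\ve^2/800$. The spaces with this property form a closed
subset of $\cA_n$, which is disjoint from $\cA_k$ by (C3). We take $2\eta$ to be
a positive lower bound for its distance from $\cA_k$.
\end{proof}

\section{Localization}\label{sec:local}

\begin{proof}[Proof of Lemma~\ref{Local}]
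By Lemma~\ref{Concave} and the compactness of $\bar B(o,R)$, there are functions
$f^1_j,\dots,f^m_j$ as in that lemma such that the sets $\{f^i_j\geq1/2\}$ cover
$B(s_j,R)$. They have common constants $\lambda\geq1$ and $\eta$, and they equal
$-1$ outside $B(s_j,R+1)$. Put $f^0_j=h_j$. We drop the index $j$ from these
functions.

By Lemma~\ref{Converge}(a), we may assume that for each nonempty
$I\subset\{0,\dots,m\}$, the fiberwise maximum of $\min_{i\in I}f^i$ converges
uniformly to a constant $m_I$. Choose $t\in(0,1/2)$ and $\mu>0$ with
$|m_I-t|>3\mu$ for all $I$. Put $A_i=\{f^i\geq t\}$.

If $m_I<t$, then $A_I$ is empty. If $m_I>t$, then every fiber has a point $y_I$
at which $f^i\geq t+2\mu$ for all $i\in I$. Suppose that $i\in I$ and
$-1<f^i(z)\leq t$. Then $2\mu/\lambda\leq d(z,y_I)\leq2R+2$. By
Lemma~\ref{Radius} and \eqref{strong}, or by (B2) if $i=0$, we obtain
\begin{equation}\label{inward}
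df^i(v)>0\quad\text{for every minimal direction $v$ from $z$ to $y_I$}.
\end{equation}

Given $z$, apply this with $I=\{i:f^i(z)=t\}$, if that set is nonempty. We get
a single vector that increases all the functions equal to $t$ at $z$. A
partition of unity gives one field $V$ with $df^i(V)>0$ on $\{f^i=t\}$ for every
$i$. It traps all the $A_i$. Since $A_0=\bigcup_{i\geq1}(A_0\cap A_i)$ and
$[A_0]$ is equivalent to $[h_j]$, Lemma~\ref{Union} applies. It gives a nonempty
$I\subset\{1,\dots,m\}$ with $\cx[A_0\cap A_I]\to\infty$ along a subsequence.
Necessarily $m_{I\cup\{0\}}>t$.

Put $F_j=\min_{i\in I}f^i-t$, and consider the homotopy
\[
\min\{F_j,\ f^0-t+\theta\},\qquad 0\leq\theta\leq1/2 .
\]
Its zeros lie in $A_I$. Each fiber of $A_I$ has diameter at most $1/4$ and
contains $y_{I\cup\{0\}}$, so $f^0\geq t-1/4$ on $A_I$. By \eqref{inward},
applied to $I\cup\{0\}$, the homotopy is regular. It shows that $[A_0\cap A_I]$
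is equivalent to $[F_j]$. Hence $\cx[F_j]\to\infty$.

Finally, lift a fine finite net of $\bar B(o,R+2)$. In every fiber, $F_j>\mu$ at
one of these lifts. By \eqref{subadd}, we may refine so that the same lift
$\sigma_j$ works over all of $U_j$, keeping $\cx[F_j]\to\infty$.
\end{proof}

\section{Rescaling}\label{sec:rescale}

\begin{proof}[Proof of Lemma~\ref{Rescale}]
Take $F=F_j$ from Lemma~\ref{Local}, with $\eta$ small. On each fiber, let
$u=\max F-F$, and define the continuous function
\[
\delta(b)=\min_{y\in E_{j,b}}\max\big\{\sqrt{u(y)},\ r_\eta(y)\big\}.
\]
If $y_1$ is a maximum point of $F$ in $E_{j,b}$, then
\begin{equation}\label{scale}
\delta(b)\leq r_\eta(y_1).
\end{equation}
So $\delta\to0$ uniformly, by Lemma~\ref{Radius}. If $k<n$, then $\delta>0$. If
$k=n$, then $\delta=0$, and we replace $\delta$ by a small positive continuous
function, to be specified below.

In either case, each fiber has a point $y_0$ with $u(y_0)\leq\delta^2$ and
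$r_\eta(y_0)\leq\delta$. We do not require $y_0$ to be continuous in $b$. Put
$\Lambda=\lambda+2$ and $C=\{u\leq\Lambda\delta^2\}$. We may assume that
$\Lambda\delta^2<\mu$, so that $C\subset\{F>0\}$.

Let $z\neq y_0$ satisfy $F(z)\geq0$. Let $\ell=d(z,y_0)$, and let $v$ be a
minimal direction from $z$ to $y_0$. Using \eqref{weak} if $\ell\leq\delta$ and
\eqref{strong} otherwise, we find that
\begin{equation}\label{ascent}
dF(v)>0\qquad\text{if }u(z)\geq\Lambda\delta^2 .
\end{equation}
If $z\in C$ and $\ell>\delta$, the midpoint inequality in \eqref{strong} gives
$\ell^2\leq(u(y_0)+u(z))/2$. Hence, in each fiber,
\begin{equation}\label{core}
C\subset\bar B(y_0,\sqrt\Lambda\,\delta).
\end{equation}

\begin{claim}
Let $h$ be continuous, and semiconcave near its zeros, with $C\subset\{h>0\}$
and $\{h\geq0\}\subset\{F>0\}$. Suppose that $dh(v)>0$ for each minimal
direction $v$ from a zero of $h$ to $y_0$. Then $[h]$ is equivalent to $[F]$.
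\end{claim}

To see this, put $c=\max F-\Lambda\delta^2$, a positive function of $b$. By
\eqref{ascent}, both $F-\theta c$ and $\min\{F-\theta c,h\}$, for
$0\leq\theta\leq1$, are regular homotopies. At $\theta=1$ both define the set
$C$, and they agree near their zeros. At $\theta=0$ they define $[F]$ and $[h]$.
This proves the Claim.

\smallskip
\emph{The case $k=n$.}
By \eqref{strong}, $F$ has a unique maximum point in each fiber. These points
form a continuous section, which we take as $y_0$. Choose $\delta$ so that
$2\sqrt\Lambda\,\delta$ is less than both $\mu/\lambda$ and the injectivity
radius of the fiber. The Claim applies to $h=2\sqrt\Lambda\,\delta-d(y_0,\cdot)$.
So $[F]$ is equivalent to a bundle of small geodesic balls about a section,
hence to a linear disk bundle. By (T1) it is elementary, contrary to
$\cx[F_j]\to\infty$.

\smallskip
\emph{The case $k<n$.}
We first move the framed section into $C$. By \eqref{ascent}, there is a smooth
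vertical field $V$ with $dF(V)>0$ on $\{F\geq0,\ u\geq\Lambda\delta^2\}$. Flow
$\sigma_j$ along $V$ until it first lies in $C$. The time needed is finite
because the fibers are compact. It is continuous in $b$ because $V$ traps $C$.
We obtain a section $s_j'$ in $C$, which is homotopic to $\sigma_j$ and hence
framed.

From now on, divide all distances in $E_{j,b}$ by $\delta(b)$. By
Lemma~\ref{Converge}(b), we may assume that the rescaled families, pointed at
$s_j'$, converge to a space $(Y,o')$, and that still $\cx[F_j]\to\infty$. The
space $Y$ has nonnegative curvature. It is noncompact, because $k\geq1$ and
$\delta\to0$. By \eqref{core}, the points $y_1$ and $s'_j(b)$ are now at most
$2\sqrt\Lambda$ apart. So \eqref{scale} and Lemma~\ref{Radius} give $\dim Y>k$.
It remains to construct the functions $h_j'$ of a bad sequence.

For all large $R'$, each $z\in Y$ with $d(o',z)=R'$ is within $R'/2$ of
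$\gamma(R')$ for some ray $\gamma$ from $o'$. Indeed, suppose that points $z_i$
at distances $R_i\to\infty$ violate this. A subsequence of minimal geodesics
$\gamma_i$ from $o'$ to $z_i$ converges to a ray $\gamma$. Toponogov's theorem
gives $d(z_i,\gamma(R_i))\leq R_i\,d(\gamma_i(1),\gamma(1))$, a contradiction.

Put $\Lambda'=2\sqrt\Lambda+1$, and fix such an $R'\geq2\Lambda'+4$. For
$L>6R'$, define a continuous $1$-Lipschitz function by
\[
\hat h(z)=\Lambda'+\min_{w\in E_{j,b}}
\Big\{d(z,w)-d(s'_j,w)+\big|d(s'_j,w)-L\big|\Big\}.
\]
For fixed $L$ and large $j$, every fiber has a point at distance $L$ from
$s_j'$, so $\hat h(s_j')=\Lambda'$. If $d(s'_j,z)=R'$, take $w$ close to
$\gamma(L)$, where $\gamma$ is a ray as above. This shows that for large $j$,
in every fiber,
\[
\hat h(z)\leq\Lambda'-R'/2+1/2<-1\qquad\text{whenever }d(s_j',z)=R' .
\]
Let $L=L_j\to\infty$ so slowly that both statements remain true. Put
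\[
h_j'=\max\{\hat h,-1\}\ \text{ on }B(s_j',R'),\qquad h_j'=-1\ \text{ elsewhere}.
\]
This function is continuous and $1$-Lipschitz, and it satisfies (B1) with $R'$
in place of $R$.

On $B(s_j',2R')$, only points $w$ with $d(s_j',w)\geq L_j-4R'$ contribute to the
minimum. By (C1), $\hat h$ is $\big(\delta+1/(L_j-6R')\big)$-concave on this
ball. This constant tends to zero uniformly, which gives (B2).

Finally, we check the hypotheses of the Claim for $h_j'$. By \eqref{core},
$h_j'\geq1$ on $C$, and in particular at $y_0$. So (B2) gives the condition on
$dh_j'$. On $B(s_j',R')$ we have $F\geq\mu-\Lambda\delta^2-\lambda R'\delta>0$.
Hence $[h_j']$ is equivalent to $[F_j]$, and (B3) holds. The rescaled families
and the functions $h_j'$ form a bad sequence with limit $Y$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BHSW}
\textbf{Botvinnik, B.; Hanke, B.; Schick, T.; Walsh, M.}
Homotopy groups of the moduli space of metrics of positive scalar curvature.
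\emph{Geom.~Topol.}~\textbf{14} (2010), 2047--2076. (\texttt{arXiv:0907.5188})

\bibitem{BWW}
\textbf{Botvinnik, B.; Walsh, M.; Wraith, D.}
Homotopy groups of the observer moduli space of Ricci positive metrics.
\emph{Geom.~Topol.}~\textbf{23} (2019), 3003--3040.

\bibitem{BGP}
\textbf{Burago, Yu.; Gromov, M.; Perelman, G.}
A.~D.~Alexandrov spaces with curvature bounded below.
\emph{Russian Math.~Surveys}~\textbf{47} (1992), no.~2, 1--58.

\bibitem{Co}
\textbf{Conley, C.}
\emph{Isolated invariant sets and the Morse index.}
CBMS Regional Conf.~Ser.~in Math.~\textbf{38}, Amer.~Math.~Soc., 1978.

\bibitem{CSS}
\textbf{Crowley, D.; Schick, T.; Steimle, W.}
The Gromoll filtration, Toda brackets and positive scalar curvature.
\emph{J.~Topol.}~\textbf{11} (2018), 1077--1111.

\bibitem{FGKO}
\textbf{Farrell, T.; Gang, Z.; Knopf, D.; Ontaneda, P.}
Sphere bundles with $1/4$-pinched fiberwise metrics.
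\emph{Trans.~Amer.~Math.~Soc.}~\textbf{369} (2017), 6613--6630.

\bibitem{FH}
\textbf{Farrell, T.; Hsiang, W.~C.}
On the rational homotopy groups of the diffeomorphism groups of discs, spheres
and aspherical manifolds.
\emph{Proc.~Sympos.~Pure Math.}~\textbf{32} (1978), 325--337.

\bibitem{Fr}
\textbf{Frenck, G.}
Characteristic numbers of manifold bundles over spheres and positive curvature
via block bundles. Appendix with J.~Reinhold. (\texttt{arXiv:2109.10306})

\bibitem{Fu1}
\textbf{Fujioka, T.}
Application of good coverings to collapsing Alexandrov spaces.
(\texttt{arXiv:2010.02520})

\bibitem{Fu2}
\textbf{Fujioka, T.}
Euler characteristics of collapsing Alexandrov spaces.
(\texttt{arXiv:2206.15104})

\bibitem{GI}
\textbf{Goette, S.; Igusa, K.}
Exotic smooth structures on topological fiber bundles II.
\emph{Trans.~Amer.~Math.~Soc.}~\textbf{366} (2014), 791--832.
(\texttt{arXiv:1011.4653})

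\bibitem{Gr}
\textbf{Gromov, M.}
Curvature, diameter and Betti numbers.
\emph{Comment.~Math.~Helv.}~\textbf{56} (1981), 179--195.

\bibitem{HLY}
\textbf{He, Y.-H.; Liu, Z.; Yau, S.-T.}
Positive sectional curvature on all smooth $7$-spheres.
(\texttt{arXiv:2609.29426})

\bibitem{He}
\textbf{Hertl, T.}
Moduli spaces of positive curvature metrics in dimension four and beyond.
(\texttt{arXiv:2310.14115})

\bibitem{Hi}
\textbf{Hitchin, N.}
Harmonic spinors.
\emph{Adv.~Math.}~\textbf{14} (1974), 1--55.

\bibitem{Ig}
\textbf{Igusa, K.}
Axioms for higher torsion invariants of smooth bundles.
\emph{J.~Topol.}~\textbf{1} (2008), 159--186. (\texttt{arXiv:math/0503250})

\bibitem{Ka}
\textbf{Kapovitch, V.}
Regularity of limits of noncollapsing sequences of manifolds.
\emph{Geom.~Funct.~Anal.}~\textbf{12} (2002), 121--137.

\bibitem{MY}
\textbf{Mitsuishi, A.; Yamaguchi, T.}
Good coverings of Alexandrov spaces. (\texttt{arXiv:1508.07110})

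\bibitem{Pe}
\textbf{Perelman, G.}
Elements of Morse theory on Aleksandrov spaces.
\emph{St.~Petersburg Math.~J.}~\textbf{5} (1994), 205--213.

\bibitem{Pt}
\textbf{Petrunin, A.}
Semiconcave functions in Alexandrov's geometry.
\emph{Surv.~Differ.~Geom.}~\textbf{11} (2007), 137--201.
(\texttt{arXiv:1304.0292})

\bibitem{RW}
\textbf{Reiser, P.; Wraith, D.}
A generalization of the Perelman gluing theorem and applications.
(\texttt{arXiv:2308.06996})

\bibitem{Ya}
\textbf{Yamaguchi, T.}
Collapsing and essential coverings. (\texttt{arXiv:1205.0441})

\end{thebibliography}
\end{document}
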